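\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Sch}{\mathscr S}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\seg}{\operatorname{seg}}
\newcommand{\Gr}{\operatorname{Gr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\title{Specht modules, diagram varieties,\\ and the Popov--Pommerening conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every diagram $D$, the Specht module of $D$ and the class of the diagram variety of $D$ involve the same partitions, that the coefficients of the first bound those of the second, and that the two agree asymptotically when $D$ is dilated. This repairs a conjecture of Liu. We also realize the Hilbert function of every projective variety unirational over $\QQ$ as a sequence of multiplicities in Specht modules, and we find for every prime $p$ a Specht module whose dimension drops in characteristic $p$. Finally, we use an explicit diagram to disprove the Popov--Pommerening conjecture: a commutative subgroup of $GL_{21}(\CC)$ generated by root subgroups has a ring of invariants that is not finitely generated.
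\end{abstract}

\section{Introduction}

A \emph{diagram} is a finite set of boxes in a grid, or equivalently a bipartite graph. The Young symmetrizer of a diagram $D$ with $n$ boxes generates a representation $S^D$ of the symmetric group $\Sigma_n$, called its \emph{Specht module}. The multiplicity $c^D_\lambda$ of the irreducible $S^\lambda$ in $S^D$ has been computed for skew shapes \cite{JamesPeel} and for percentage-avoiding diagrams \cite{ReinerShimozono}. Liu \cite{Liu} showed that for a forest, $\dim S^D$ is the normalized volume of the matching polytope, and he later classified the diagrams with complete branching rules \cite{LiuBranching}. He asked in \cite{Liu} whether the connection with geometry extends to more general diagrams.

In his thesis \cite{LiuThesis} he proposed an answer for all diagrams at once. The matrices supported on $D$ form an affine space whose closure in a Grassmannian is the \emph{diagram variety} $Y_D$. Liu conjectured that the Schubert coefficients $d^D_\lambda$ of $Y_D$ are equal to the $c^D_\lambda$, and he proved this for skew shapes and forests. Pawlowski \cite{Pawlowski} found a counterexample, and he proved that $d^D_\lambda\le c^D_\lambda$ when $D$ is the complement of a permutation diagram.

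Our first result is that much of the conjecture holds with no hypothesis on $D$. We always have $d^D_\lambda\le c^D_\lambda$, and one of these numbers vanishes only if the other does. Moreover, if every column of $D$ is repeated $k$ times, then the conjecture becomes true to leading order in $k$, both in total and at each rational point in the interior of the moment polytope.

Our second result is that on the boundary of that polytope the multiplicities are universal. Given a projective variety that is unirational over $\QQ$, we construct $D$ and $\lambda$ such that $c^{kD}_{k\lambda}$ is its Hilbert function, while $d^{kD}_{k\lambda}=1$ for all $k$. For northwest diagrams, Magyar \cite{Magyar} proved that the dimensions of the modules do not depend on the field and that the associated configuration varieties are normal. We deduce that both statements fail in general, the first in every positive characteristic.

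Our third result concerns the unipotent group $U_D$ whose orbit closure is $Y_D$. Popov and Pommerening conjectured in the late 1970s that Hilbert's fourteenth problem has a positive answer for subgroups of a reductive group that are normalized by a maximal torus (see \cite{Grosshans}, \cite{Berczi}). This is known for unipotent radicals of parabolic subgroups \cite{Grosshans}, for families treated by Pommerening using straightening laws \cite{Pommerening}, and for the Borel-regular families of B\'erczi \cite{Berczi}. We show that it fails for $U_D\subset GL_{21}(\CC)$, where $D$ is an explicit diagram with 48 boxes. To our knowledge this is the first counterexample.

All three results come from the matrix with entries $x_{ia}y_{jb}$, where $(i,j)$ runs over $D$ and $(a,b)$ over a Young diagram. Determinants of this kind occur as semi-invariants of quivers \cite{DerksenWeyman} and in Belkale's construction of tensor invariants from Schubert problems \cite{Belkale}. Our proof of the inequality adapts Belkale's argument. Special cases of the matrix define the tensor and bipartite rigidity matroids (\cite{KNN}, \cite{BDGGL}). The universality theorem uses von Staudt's constructions, in the form given by von Neumann \cite{vonNeumann}, as does Mn\"ev's theorem \cite{Mnev}. The third result is a reduction to the examples of Nagata \cite{Nagata} and Mukai \cite{Mukai}.

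In Section 2, we will express $c^D_\lambda$ through a single determinant. In Section 3, we will state the comparison with diagram varieties and prove its exact parts, and in Section 4 we will prove its asymptotic parts. Section 5 contains the universality theorem and its consequences. Section 6, which can be read on its own, contains the counterexample to the Popov--Pommerening conjecture. We end with some questions in Section 7.

\section{Specht modules}

In this section, we fix notation and describe the multiplicity spaces of an arbitrary Specht module. (See \cite{FultonYT} for background.)

Let $D\subset[r]\times[s]$ have $n$ boxes, and let $D_j\subset[r]$ be its $j$th column. Number the boxes, let $R_D,C_D\subset\Sigma_n$ be the row and column stabilizers, and put
\[R(D)=\sum_{\sigma\in R_D}\sigma,\qquad C(D)=\sum_{\sigma\in C_D}\sgn(\sigma)\sigma.\]
Let $x=(x_{ia})$ and $y=(y_{jb})$ be matrices of variables of sizes $r\times r$ and $s\times s$.

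\begin{defn}
The \emph{Specht module} of $D$ over a field $K$ is $S^D_K=K[\Sigma_n]C(D)R(D)$, and we write $S^D=S^D_\CC$. The \emph{Schur module} $\Sch^D\subset\CC[x]$ is the span of the products
\[\prod_{j=1}^s\det(x_{ia})_{i\in D_j,\,a\in I_j},\qquad I_j\subset[r],\quad |I_j|=|D_j|.\]
\end{defn}

By Young's rule, $c^D_\lambda=0$ unless $\lambda$ fits in the $r\times s$ rectangle, and we consider only such partitions. The group $GL_r$ acts on $\Sch^D$ by column operations on $x$. As a module, $\Sch^D$ is isomorphic to $(\CC^r)^{\otimes n}C(D)R(D)$, so it contains the irreducible $\Sch^\lambda$ with multiplicity $c^D_\lambda$. Thus $c^D_\lambda$ is the dimension of the space $H^D_\lambda\subset\Sch^D$ of highest weight vectors of weight $\lambda$. These are the elements that have degree $\lambda_a$ in column $a$ of $x$ and are unchanged when a multiple of a column is added to a later column.

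Write $D|D'$ for two diagrams placed side by side in the same $r$ rows, and $kD$ for the diagram in which each column of $D$ is repeated $k$ times. Then $\Sch^{D|D'}=\Sch^D\cdot\Sch^{D'}$, so
\begin{equation}\label{product}
H^D_\lambda\cdot H^{D'}_\mu\subset H^{D|D'}_{\lambda+\mu}.
\end{equation}

\begin{defn}
For a partition $\lambda$ of $n$, let
\[\Delta_{D,\lambda}(x,y)=\det(x_{ia}y_{jb})_{(i,j)\in D,\ (a,b)\in\lambda}.\]
\end{defn}

\begin{prop}\label{det}
The coefficients of $\Delta_{D,\lambda}$ as a polynomial in $y$ span $H^D_\lambda$. In particular, $S^\lambda$ occurs in $S^D$ if and only if $\Delta_{D,\lambda}\ne0$.
\end{prop}
\begin{proof}
Group the rows of the determinant according to $j$. Laplace expansion shows that the coefficients lie in $\Sch^D$. Adding a multiple of a column of $x$ to a later one performs elementary column operations on the determinant, since $\lambda$ is a Young diagram. Hence the coefficients lie in $H^D_\lambda$, and it remains to find the dimension of their span.

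Let $(i_h,j_h)$ and $(a_h,b_h)$, for $h\in[n]$, be the boxes of $D$ and $\lambda$. Then
\[\Delta_{D,\lambda}=\sum_{\sigma\in\Sigma_n}\sgn(\sigma)x^\sigma y^\sigma,\qquad x^\sigma=\prod_hx_{i_ha_{\sigma(h)}},\quad y^\sigma=\prod_hy_{j_hb_{\sigma(h)}}.\]
The monomial $x^\sigma$ records exactly the double coset $R_\lambda\sigma R_D$, and $y^\sigma$ records exactly $C_\lambda\sigma C_D$. So $\iota(x^\sigma)=R(\lambda)\sigma R(D)$ defines an injective linear map on the span of the $x^\sigma$, and the coefficient of $y^\tau$ is
\[\Delta_\tau=\sum_{\sigma\in C_\lambda\tau C_D}\sgn(\sigma)x^\sigma.\]
It follows that
\begin{equation}\label{iota}
R(\lambda)C(\lambda)\,\tau\,C(D)R(D)=\sgn(\tau)\,|C_\lambda\cap\tau C_D\tau^{-1}|\;\iota(\Delta_\tau).
\end{equation}
Thus the $\iota(\Delta_\tau)$ span $R(\lambda)C(\lambda)S^D$. This space has dimension $c^D_\lambda$, because $R(\lambda)C(\lambda)$ is $n!/\dim S^\lambda$ times a primitive idempotent belonging to $S^\lambda$.
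\end{proof}

We will need an integral version in Section 5.

\begin{lemma}\label{integral}
Suppose that $\dim S^D_{\FF_p}=\dim S^D$. If $f\in H^D_\lambda$ has integer coefficients, then $n!\,f$ is a $\ZZ_{(p)}$-linear combination of the $\Delta_\tau$.
\end{lemma}
\begin{proof}
By hypothesis, the nonzero elementary divisors of right multiplication by $C(D)R(D)$ on $\ZZ[\Sigma_n]$ are prime to $p$. Since $\iota(f)\in S^D$ has integer coefficients, we get $\iota(f)=zC(D)R(D)$ with $z\in\ZZ_{(p)}[\Sigma_n]$. Left multiplication by $R(\lambda)C(\lambda)$ scales $\iota(f)$ by $n!/\dim S^\lambda$. Now apply \eqref{iota}.
\end{proof}

\section{Diagram varieties}

In this section, we state the comparison between Specht modules and diagram varieties, and we prove the parts of it that do not involve dilation.

Let $A=\CC^r$ and $B=\CC^s$. For an $r\times s$ matrix $M$, let $P_M=\{(\alpha,\alpha M)\mid\alpha\in A\}\subset A\oplus B$ be the row span of $[\,I\mid M\,]$. Let $L_D$ be the space of matrices that vanish outside $D$.

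\begin{defn}
The \emph{diagram variety} $Y_D\subset\Gr(r,A\oplus B)$ is the closure of $\{P_M\mid M\in L_D\}$. We write $d^D_\lambda=\int_{Y_D}\sigma_\lambda$, where $\sigma_\lambda$ is the Schubert class of the partition $\lambda$ of $n$.
\end{defn}

Liu's conjecture is the statement that $d^D_\lambda=c^D_\lambda$. (In \cite{Pawlowski} the variety is indexed by the complement of $D$. The two formulations are equivalent by Magyar's theorem on complementary diagrams \cite{Magyar}.)

\begin{defn}
The \emph{moment polytope} $\mathcal P_D$ is the convex hull of the points $\mu/k$ with $k\ge1$ and $c^{kD}_\mu>0$.
\end{defn}

\begin{thm}\label{main}
The following hold for every diagram $D$.
\begin{enumerate}
\item For all $\lambda$, we have $d^D_\lambda\le c^D_\lambda$.
\item For all $\lambda$, we have $d^D_\lambda>0$ if and only if $c^D_\lambda>0$.
\item As $k\to\infty$,
\[\sum_\mu d^{kD}_\mu\dim\Sch^\mu=\bigl(1-O(1/k)\bigr)\sum_\mu c^{kD}_\mu\dim\Sch^\mu.\]
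\item If $c^D_\lambda>0$ and $\lambda$ lies in the relative interior of $\mathcal P_D$, then $d^{kD}_{k\lambda}/c^{kD}_{k\lambda}\to1$.
\end{enumerate}
\end{thm}

After $D$ is replaced by a multiple, part (4) applies to every rational point in the relative interior. Theorem~\ref{universal} will show that it can fail on the boundary.

\medskip

We first recall what $d^D_\lambda$ counts. Let $F$ be a flag $F_1\subset\dots\subset F_r$ in $A\oplus B$ with $\dim F_a=s+a-\lambda_a$. The variety
\[\Omega(F)=\{P\mid \dim(P\cap F_a)=a\text{ for all }a\}\]
is smooth of codimension $n$, and its closure has class $\sigma_\lambda$. Its tangent space at $P$ consists of the maps $P\to(A\oplus B)/P$ that send each $P\cap F_a$ into the image of $F_a$. Call $M\in L_D$ a \emph{solution} for $F$ if $P_M\in\Omega(F)$. By Kleiman's transversality theorem \cite{Kleiman}, a general $F$ has exactly $d^D_\lambda$ solutions, all of them transverse, and $Y_D$ meets the closure of $\Omega(F)$ nowhere else.

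A solution $M$ determines subspaces
\[A^M_a=\{\alpha\mid(\alpha,\alpha M)\in F_a\}\subset A,\qquad B^M_a=\{\beta-\alpha M\mid(\alpha,\beta)\in F_a\}\subset B,\]
of dimension $a$ and codimension $\lambda_a$, respectively. In the chart of $r\times s$ matrices, the tangent space of $\Omega(F)$ at $M$ is $\{Z\mid A^M_aZ\subset B^M_a\text{ for all }a\}$, and that of $Y_D$ is $L_D$. Choose invertible matrices $x^M$ and $y^M$ such that the first $a$ columns of $x^M$ span $A^M_a$ and the first $\lambda_a$ columns of $y^M$ span the annihilator of $B^M_a$.

\begin{lemma}\label{diagonal}
Let $M$ and $M'$ be transverse solutions for $F$. Then $\Delta_{D,\lambda}(x^M,y^{M'})\ne0$ if and only if $M=M'$.
\end{lemma}
\begin{proof}
A matrix $Z\in L_D$ satisfies $A^M_aZ\subset B^{M'}_a$ for all $a$ exactly when
\[\sum_{(i,j)\in D}x^M_{ia}Z_{ij}y^{M'}_{jb}=0\qquad\text{for all }(a,b)\in\lambda.\]
So the determinant vanishes exactly when there is a nonzero such $Z$. If $M=M'$, there is none, by transversality. If $M\ne M'$, we may take $Z=M-M'$. Indeed, for $\alpha\in A^M_a$ we have $(\alpha,\alpha M)\in F_a$, so $\alpha M-\alpha M'\in B^{M'}_a$.
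\end{proof}

By \eqref{product}, we have $c^{D|D'}_{\lambda+\mu}\ge c^D_\lambda$ whenever $c^{D'}_\mu>0$. The second ingredient is that the intersection numbers behave in the same way.

\begin{prop}\label{monotone}
If $c^{D'}_\mu>0$, then $d^{D|D'}_{\lambda+\mu}\ge d^D_\lambda$.
\end{prop}
\begin{proof}
Let $D'\subset[r]\times[s']$. By Proposition~\ref{det}, there is an invertible $y'$ with $\Delta_{D',\mu}(\,\cdot\,,y')\ne0$. Let $B'_a\subset\CC^{s'}$ be the annihilator of its first $\mu_a$ columns. Call a complete flag $A_\bullet$ in $A$ \emph{good} if no nonzero $Z'\in L_{D'}$ satisfies $A_aZ'\subset B'_a$ for all $a$. As in the previous proof, this is the nonvanishing of $\Delta_{D',\mu}(\,\cdot\,,y')$, so the good flags form a dense open set.

Consider the variety of pairs $(M,F)$ with $M$ a solution for $F$. The shear $(\alpha,\beta)\mapsto(\alpha,\beta-\alpha M)$ identifies it with $L_D\times\mathcal O$, where $\mathcal O$ is the set of flags with $\dim(A\cap F_a)=a$ for all $a$. The set $\mathcal O$ is a single orbit of the stabilizer of $A$, and it has codimension $n$. So the variety of pairs is irreducible and has the same dimension as the variety of all $F$. Every complete flag in $A$ occurs as $A^M_\bullet$ for some pair. Hence the pairs for which $A^M_\bullet$ is not good form a proper closed subset, and a general $F$ belongs to no such pair.

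Fix a general $F$ and put $\tilde F_a=F_a\oplus B'_a$. This is a flag of the type belonging to $\lambda+\mu$. For each of the $d^D_\lambda$ solutions $M$ for $F$, the matrix $[\,M\mid0\,]\in L_{D|D'}$ is a solution for $\tilde F$, with associated subspaces $A^M_a$ and $B^M_a\oplus B'_a$. It is transverse, since $M$ is transverse and $A^M_\bullet$ is good. By the implicit function theorem, these solutions persist when $\tilde F$ is moved to a nearby general flag.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts (1) and (2)]
Let $F$ be general. By Proposition~\ref{det}, the $d^D_\lambda$ polynomials $\Delta_{D,\lambda}(x,y^M)$ lie in $H^D_\lambda$, and by Lemma~\ref{diagonal} they are linearly independent. This proves (1). For (2), apply Proposition~\ref{monotone} with the first diagram empty. Its variety is a point, so we obtain $d^{D'}_\mu\ge1$ whenever $c^{D'}_\mu>0$.
\end{proof}

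The Pl\"ucker degree of $Y_D$ is $\sum_\lambda d^D_\lambda\dim S^\lambda$, so part (1) reduces Liu's conjecture to one numerical identity.

\begin{cor}
For every diagram, $\dim S^D\ge\deg Y_D$. Equality holds if and only if $d^D_\lambda=c^D_\lambda$ for all $\lambda$.
\end{cor}

\section{Configuration varieties}

In this section, we finish the proof of Theorem~\ref{main} by computing both sums in part (3) on one variety, introduced by Magyar \cite{Magyar}.

\begin{defn}
The \emph{configuration variety} $\mathcal F_D\subset\prod_j\Gr(|D_j|,\CC^r)$ is the closure of the set of tuples $(U_1,\dots,U_s)$ with $U_j=\operatorname{span}\{x_i\mid i\in D_j\}$, where $x_1,\dots,x_r$ ranges over the bases of $\CC^r$.
\end{defn}

The Pl\"ucker--Segre coordinates of such a tuple are the products of minors that span $\Sch^D$. Hence the homogeneous coordinate ring of $\mathcal F_D$ is $\bigoplus_k\Sch^{kD}$. With $e=\dim\mathcal F_D$, we get
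\begin{equation}\label{hilbert}
\sum_\mu c^{kD}_\mu\dim\Sch^\mu=\dim\Sch^{kD}=\frac{\deg\mathcal F_D}{e!}\,k^e+O(k^{e-1}).
\end{equation}

Define $\mathcal G_D\subset(\PP^{r-1})^r\times\mathcal F_D$ in the same way, but recording the lines $\CC x_i$ as well. It carries tautological line bundles $\ell_i$ and tautological bundles $\mathcal U_j$. Write $\seg(\mathcal E)$ for the Segre class of a vector bundle, the inverse of its total Chern class. If $\mathcal E$ is a subbundle of the trivial bundle with fiber $W$ on a projective variety, and the map $\PP(\mathcal E)\to\PP(W)$ is birational onto its image, then that image has degree $\int\seg(\mathcal E)$ \cite[Section 3.1]{FultonIT}.

\begin{prop}\label{segre}
For every diagram,
\[\sum_\mu d^D_\mu\dim\Sch^\mu=\int_{\mathcal G_D}\seg\Bigl(\bigoplus_i\ell_i\oplus\bigoplus_j\mathcal U_j\Bigr).\]
\end{prop}
\begin{proof}
Let $\mathcal M$ be the closure of $\{[\,X\mid XM\,]\mid X\in GL_r,\ M\in L_D\}$ in the projective space of $r\times(r+s)$ matrices. We compute its degree in two ways.

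The rows of such a matrix form a basis of $P_M$. So if $\mathcal T$ is the tautological subbundle on $Y_D$, then $\PP(\mathcal T^{\oplus r})$ maps birationally onto $\mathcal M$. We have $\seg(\mathcal T)=1+\sigma_1+\sigma_2+\cdots$, and Pieri's rule gives $\seg(\mathcal T)^r=\sum_\mu(\dim\Sch^\mu)\sigma_\mu$. Thus $\deg\mathcal M$ is the left side.

The columns of such a matrix are a basis $x_1,\dots,x_r$, followed by an arbitrary vector from each $U_j$. So the projectivization of the bundle on the right side also maps birationally onto $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part (3)]
Repeating columns does not change $\mathcal G_D$. So Proposition~\ref{segre} gives
\[\sum_\mu d^{kD}_\mu\dim\Sch^\mu=\int_{\mathcal G_D}\seg\Bigl(\bigoplus_i\ell_i\Bigr)\seg\Bigl(\bigoplus_j\mathcal U_j\Bigr)^k.\]
The class $\seg(\bigoplus_j\mathcal U_j)=1+h+\cdots$ is pulled back from $\mathcal F_D$, where $h$ is the hyperplane class. Hence the integral is a polynomial in $k$ of degree at most $e$, and the coefficient of $k^e$ is
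\[\frac{\deg\mathcal F_D}{e!}\int_\Phi\seg\Bigl(\bigoplus_i\ell_i\Bigr),\]
where $\Phi\subset(\PP^{r-1})^r$ is a general fiber of $\mathcal G_D\to\mathcal F_D$. The last integral is the sum of the multidegrees of $\Phi$, so it is at least 1. Comparing with \eqref{hilbert} and using part (1), we find that
\begin{equation}\label{error}
0\le\sum_\mu\bigl(c^{kD}_\mu-d^{kD}_\mu\bigr)\dim\Sch^\mu=O(k^{e-1}).
\end{equation}
Dividing by \eqref{hilbert} gives the result.
\end{proof}

To pass from this average to individual coefficients, we use monotonicity.

\begin{proof}[Proof of Theorem~\ref{main}, part (4)]
For $\gamma=(k,\mu)$, write $c(\gamma)=c^{kD}_\mu$, $d(\gamma)=d^{kD}_\mu$, and $w(\gamma)=\dim\Sch^\mu$, and call $k$ the \emph{level} of $\gamma$. The algebra $\bigoplus_{k,\mu}H^{kD}_\mu$ is finitely generated, since it is the ring of invariants of a maximal unipotent subgroup in a finitely generated $GL_r$-algebra \cite{Grosshans}. So $\Gamma=\{\gamma\mid c(\gamma)>0\}$ is a finitely generated monoid. Write $\gamma\preceq\gamma'$ if $\gamma'-\gamma\in\Gamma$. The functions $c$, $d$, and $w$ are nondecreasing in this order, by \eqref{product}, Proposition~\ref{monotone}, and Weyl's dimension formula.

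Let $\gamma_0=(1,\lambda)\in\Gamma$. As $\lambda$ is in the relative interior, some multiple $q\gamma_0$ is a combination of all the generators with positive integer coefficients. An element $\gamma\in\Gamma$ of level $j$ is a sum of at most $j$ generators, so $\gamma\preceq qj\gamma_0$.

Fix $0<\varepsilon<1/q$. Put $j=\lfloor\varepsilon k\rfloor$, $k'=k-qj$, and $\delta=\max\{0,\,c(k'\gamma_0)-d(k\gamma_0)\}$. For each $\gamma\in\Gamma$ of level $j$, we have
\[k'\gamma_0\preceq k'\gamma_0+\gamma\preceq k\gamma_0.\]
Hence $c-d$ is at least $\delta$ at $k'\gamma_0+\gamma$. Also $c(\gamma)\le c(k\gamma_0)$. Summing over these $\gamma$ and applying \eqref{error} at level $k'+j$ gives
\[\frac{\delta}{c(k\gamma_0)}\dim\Sch^{jD}\le\delta\sum_\gamma w(\gamma)\le\sum_\gamma(c-d)(k'\gamma_0+\gamma)\,w(k'\gamma_0+\gamma)=O(k^{e-1}).\]
By \eqref{hilbert}, it follows that $\delta/c(k\gamma_0)\to0$.

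Finally, $c(k\gamma_0)$ is the Hilbert function of a finitely generated graded algebra, so it is eventually a quasi-polynomial. Being nondecreasing, it is asymptotic to a constant times $k^m$ for some $m$. Thus $c(k'\gamma_0)/c(k\gamma_0)\to(1-q\varepsilon)^m$, and so
\[\liminf_{k\to\infty}\frac{d(k\gamma_0)}{c(k\gamma_0)}\ge(1-q\varepsilon)^m.\]
Letting $\varepsilon\to0$ and using part (1) completes the proof.
\end{proof}

\section{Universality}

In this section, we build diagrams with prescribed multiplicity spaces. For a space $V$ of polynomials, $V^k$ denotes the span of the products of $k$ elements of $V$.

\begin{thm}\label{universal}
Let $V\ne0$ be the complex span of $f_1,\dots,f_m\in\ZZ[t_1,\dots,t_q]$. There are a diagram $D$, a partition $\lambda$, a nonzero rational function $\alpha(x)$, and an identification of $t_1,\dots,t_q$ with algebraically independent rational functions of $x$, such that for all $k\ge1$,
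\[H^{kD}_{k\lambda}=\alpha^kV^k\qquad\text{and}\qquad d^{kD}_{k\lambda}=1.\]
In particular, $\bigoplus_kH^{kD}_{k\lambda}$ is the homogeneous coordinate ring of the projective variety parametrized by $[f_1:\dots:f_m]$, and $c^{kD}_{k\lambda}$ is its Hilbert function.
\end{thm}

Repeating a polynomial if necessary, we assume that $m\ge2$. We put $l=m+1$, and we will take
\[\lambda=(s^l,2^{r-l}),\]
the union of the first $l$ rows and the first two columns of the rectangle. The matrix in the definition of $\Delta_{kD,k\lambda}$ is the coefficient matrix of the linear system
\begin{equation}\label{system}
(xWy^T)_{ij}=0\qquad\text{for }(i,j)\in kD,
\end{equation}
where $y$ has size $ks\times ks$ and the unknown matrix $W$ is supported on $k\lambda$. We will choose $D$ so that this system can be solved by hand.

To keep track of determinants, let $\mathcal R_x$ be the ring of fractions $f/g$ with $f,g\in\ZZ[x]$ and $g$ primitive. An element of $\mathcal R_x$ is a unit if and only if its image in $\FF_p(x)$ is nonzero for every prime $p$. Define $\mathcal R_y$ likewise. Call a function \emph{split} if it is a unit of $\mathcal R_x$ times a unit of $\mathcal R_y$.

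We allow two operations on linear systems. We may change the unknowns or the equations by a matrix with split determinant. We may also use some equations to eliminate equally many unknowns, if the corresponding square block has split determinant. Systems related by these operations are \emph{equivalent}. If one of two equivalent systems is square, then so is the other, and their determinants differ by a split factor.

\begin{defn}
A \emph{pin row} is a row with boxes in columns 1 and 2, and its other boxes are called \emph{pins}. A \emph{tie} $(j;j',j'')$ is a set of $l$ rows, each having boxes in exactly the three distinct columns $j,j',j''>2$.
\end{defn}

Let $v_i=(x_{i1},\dots,x_{il})^T$. Let $u$ consist of the first $2k$ columns of $y$, and let $u_j$ be the $k\times2k$ block of $u$ indexed by the copies of column $j$ of $D$. Any two of these blocks form a matrix that is invertible over $\mathcal R_y$. So each tie determines $\phi,\psi\in GL_k(\mathcal R_y)$ by
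\[u_j=\phi u_{j'}+\psi u_{j''}.\]

\begin{lemma}\label{reduce}
Suppose that the rows of $D$ are partitioned into pin rows and ties. Then \eqref{system} is equivalent to the following system in unknown $k\times l$ matrices $\xi_3,\dots,\xi_s$:
\[\xi_jv_i=0\ \text{ for each pin }(i,j),\qquad \xi_j=\phi\xi_{j'}+\psi\xi_{j''}\ \text{ for each tie }(j;j',j'').\]
\end{lemma}
\begin{proof}
Write $y=[\,u\mid\bar u\,]$. Subtracting combinations of the columns of $u$ from $\bar u$ amounts to a unipotent change of $W$, so we may assume that the first $2k$ rows of $\bar u$ vanish. Its other rows then form a matrix invertible over $\mathcal R_y$. Divide $\bar u$ into blocks $\bar u_j$ as we did $u$.

Let $W_1$ be the first $2k$ columns of $W$, and let $W_2$ be the remaining $l\times k(s-2)$ block. Let $\eta_i$ be the transpose of row $i$ of $xW_1$, and let $\xi_j=\bar u_jW_2^T$, so that $\xi_1=\xi_2=0$. This change of unknowns has split determinant. The equations become
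\[\xi_jv_i+u_j\eta_i=0\qquad\text{for }(i,j)\in D.\]
In a pin row, the first two boxes eliminate $\eta_i$ and give $\eta_i=0$. In a row of a tie, the boxes in columns $j'$ and $j''$ eliminate $\eta_i$, leaving $(\xi_j-\phi\xi_{j'}-\psi\xi_{j''})v_i=0$. The $l$ vectors $v_i$ of a tie form a matrix invertible over $\mathcal R_x$, so we may cancel them.
\end{proof}

We will use pin rows labeled $0,1,\dots,l$ and $1',\dots,q'$. Let $K$ be any of the fields $\QQ(x)$ and $\FF_p(x)$. Each pin row $i$ gives a hyperplane $\Pi_i=\{\zeta\mid\zeta v_i=0\}$ in the space $K^l$ of row vectors. Let $e_1,\dots,e_l$ be the basis of $\mathcal R_x^l$ with $e_av_0=1$ and $e_av_b=0$ for distinct $a,b\in[l]$. Put
\[t_i=\frac{e_1v_{i'}}{e_2v_{i'}}\in\mathcal R_x.\]
These functions are algebraically independent, since $t_i$ is the only one that depends on $v_{i'}$.

\begin{defn}
A \emph{construction} is an expression formed from the $\Pi_i$ by sums and intersections such that, over each field $K$, every sum is direct and the two subspaces in every intersection span $K^l$.
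\end{defn}

By a \emph{formula} for an integer polynomial we mean an expression in $1,t_1,\dots,t_q$ using subtraction and multiplication.

\begin{lemma}\label{staudt}
For every integer polynomial $f$ and all distinct $a,b\in[l]$, there is a construction with value $P_{ab}(f)=\langle e_a-fe_b\rangle$. For fixed $l$, its length is linear in the length of a formula for $f$.
\end{lemma}
\begin{proof}
With indices ranging over $[l]$, we have constructions
\[E_a=\langle e_a\rangle=\bigcap_{c\ne a}\Pi_c,\qquad P_{ab}(1)=\Pi_0\cap\bigcap_{c\ne a,b}\Pi_c,\qquad P_{12}(t_i)=\Pi_{i'}\cap\bigcap_{c\ge3}\Pi_c.\]
For distinct $a,b,c$, we have
\[P_{ac}(fg)=\bigl(P_{ab}(f)+P_{bc}(g)\bigr)\cap\Pi_b.\]
Taking $f$ or $g$ to be 1 lets us change either subscript, so we can pass between any two pairs of subscripts in at most three steps. Next, let
\[J_{ab}(g)=P_{ab}(g)+\sum_{c\ne a,b}E_c.\]
In the basis $e_1,\dots,e_l$, this is the hyperplane $\zeta_b=-g\zeta_a$. Then
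\[Q=\bigl(P_{12}(f)+P_{23}(1)\bigr)\cap J_{13}(g)=\langle e_1-(f-g)e_2-ge_3\rangle,\qquad P_{12}(f-g)=(Q+E_3)\cap\Pi_3.\]
Whatever the values of $f$ and $g$, each sum above is direct, and each intersection is with a hyperplane that does not contain the other subspace. Each input is used once, which gives the bound on the length.
\end{proof}

We now assemble the diagram. It will be useful to treat several lists of polynomials at once.

\begin{prop}\label{factor}
Let $f_{ha}\in\ZZ[t_1,\dots,t_q]$ for $h\in[N]$ and $a\in[m]$. There is a diagram $D$ with $|D|=|\lambda|$ such that for every $k$,
\[\Delta_{kD,k\lambda}=(\text{a split function})\cdot\prod_{h=1}^N\det\Bigl(\sum_{a=1}^mf_{ha}(t)\,G_{ha}\Bigr),\]
where the $G_{ha}$ are $k\times k$ matrices over $\mathcal R_y$. When $k=1$, the $m^N$ products $G_{1a_1}\cdots G_{Na_N}$ are linearly independent over $\CC$. For fixed $m$ and $q$, the size of $D$ is linear in the total length of formulas for the $f_{ha}$.
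\end{prop}
\begin{proof}
We first turn a construction into a set of columns, one of them called the root. An occurrence of $\Pi_i$ becomes a new column with a pin in row $i$. For an intersection, we identify the roots of the two parts. For a sum, we add a new root $j$ and a tie $(j;j',j'')$, where $j'$ and $j''$ are the roots of the two parts. The columns then form a rooted tree in which $j$ is the parent of $j'$ and $j''$.

Consider the \emph{scalar system} in unknowns $\zeta_j\in K^l$, with equations $\zeta_jv_i=0$ for the pins and $\zeta_j=\zeta_{j'}+\zeta_{j''}$ for the ties. By induction on the construction, evaluation at the root is a bijection from the solutions to the value of the construction, and the number of unknowns exceeds the number of equations by the dimension of that value. So the equations are independent. In particular, no pin is placed twice.

The corresponding part of the system in Lemma~\ref{reduce} is equivalent to $k$ copies of the scalar system. To see this, put $\gamma_j=I$ at the root, and put $\gamma_{j'}=\gamma_j\phi$ and $\gamma_{j''}=\gamma_j\psi$ for each tie. Use the unknowns $\zeta_j=\gamma_j\xi_j$, and multiply the equation of each pin $(i,j)$ or tie $(j;j',j'')$ on the left by $\gamma_j$.

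Now fix $h$ and write $f_a=f_{ha}$. Apply the procedure to the construction
\[J_{l1}(f_1)\cap\dots\cap J_{lm}(f_m)\cap(E_1+\dots+E_l)=\Bigl\langle e_l-\sum_{a=1}^mf_ae_a\Bigr\rangle.\]
Let $j_a$ be the root of the summand $E_a$ in the last factor. The left sides of the scalar system, together with the $e_l$-coordinate of the root, form a square system that is invertible over every $K$, and hence over $\mathcal R_x$. So we may eliminate all the unknowns of this tree except the $e_l$-coordinate $z$ of the root, which is a column vector of length $k$. We obtain $\zeta_{j_a}=-f_a\,ze_a$ for $a\in[m]$.

Put $w_1=j_1$. For $2\le a\le m$, add a new column $w_a$ and a tie $(w_a;w_{a-1},j_a)$, with matrices $\phi_a$ and $\psi_a$. Add one more pin $(0,w_m)$. The new ties eliminate $\xi_{w_2},\dots,\xi_{w_m}$. Since $e_av_0=1$, the last pin then reads
\[\sum_{a=1}^mf_aG_az=0,\qquad G_a=\phi_m\cdots\phi_{a+1}\psi_a\gamma_{j_a}^{-1},\]
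where $\psi_1=I$.

Carry this out for every $h$, sharing the pin rows and columns 1 and 2, and let $D$ be the result. Then \eqref{system} is equivalent to a square block diagonal system with blocks $\sum_af_{ha}G_{ha}$. This proves that $|D|=|\lambda|$ and gives the formula. The bound on the size follows from Lemma~\ref{staudt}.

Finally, let $k=1$. Each $u_{w_a}$ with $a\ge2$ is a pair of new variables. So the scalars $\phi_a$ and $\psi_a$, for all $a\ge2$ and all $h$, are algebraically independent over the field generated by the $u_j$ of the trees, and this field contains the $\gamma_j$. Up to nonzero factors from this field, the products $G_{1a_1}\cdots G_{Na_N}$ are distinct monomials in those scalars.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal}]
Apply Proposition~\ref{factor} with $N=1$. By Proposition~\ref{det}, $H^{kD}_{k\lambda}$ is spanned by the specializations of $\Delta_{kD,k\lambda}$ at general $y$. For $k=1$, this gives $H^D_\lambda=\alpha V$, where $\alpha$ is the factor in $\mathcal R_x$ of the split function. For every $k$, it gives $\dim H^{kD}_{k\lambda}\le\dim V^k$, since the determinant is a form of degree $k$ in the $f_a$. But $\alpha^kV^k\subset H^{kD}_{k\lambda}$ by \eqref{product}, so these two spaces are equal.

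For the partition $k\lambda$, the closure of $\Omega(F)$ is $\{P\mid F_l\subset P\subset F_r\}$. The conditions $F_l\subset P_M\subset F_r$ are affine-linear in $M$, so a finite set of solutions has at most one element. Thus $d^{kD}_{k\lambda}\le1$, and equality holds by Theorem~\ref{main}(2).
\end{proof}

Since we kept track of units over $\ZZ$, the construction also detects the characteristic.

\begin{cor}\label{char}
For every prime $p$, there is a diagram $D$ with $O(\log p)$ boxes such that
\[\dim S^D_{\FF_p}<\dim S^D_\CC.\]
\end{cor}
\begin{proof}
Apply Proposition~\ref{factor} with $m=2$ and $q=1$ to the list $(t-p^N,\,t^N)$ and $N-1$ copies of the list $(1,t)$. The binary expansion of $p$ gives a formula for it of length $O(\log p)$. So $D$ has $n\le\kappa N\log p$ boxes, for an absolute constant $\kappa$. Fix an integer $N>\kappa$.

Let $\Lambda\subset\ZZ[t]$ be the $\ZZ$-span of $(t-p^N)t^i$ and $t^{N+i}$ for $0\le i<N$, and let $g_1,g_2,\dots$ be a basis of $\Lambda$. By Propositions~\ref{det} and \ref{factor}, we have $H^D_\lambda=\alpha\,\CC\Lambda$ and
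\[\Delta_{D,\lambda}=\sum_b\alpha\,g_b(t)\,\beta_b,\]
where $\alpha\in\mathcal R_x$ and $\beta_b\in\mathcal R_y$. The $\alpha g_b$ are linearly independent, so the $\beta_b$ are polynomials. By Gauss's lemma they have integer coefficients. Hence every $\Delta_\tau$ lies in $\alpha\Lambda$.

Dividing $t^N$ by $t-p^N$ shows that $p^{N^2}\in\Lambda$. So $\alpha\in H^D_\lambda$, and it has integer coefficients, again by Gauss's lemma. If the two dimensions were equal, Lemma~\ref{integral} would give $n!\in\ZZ_{(p)}\Lambda$. Substituting $t=p^N$, we would find that $p^{N^2}$ divides $n!$. But the exponent of $p$ in $n!$ is at most $n/(p-1)\le\kappa N<N^2$.
\end{proof}

For large $p$ these diagrams have fewer than $p$ boxes. So the dimension can drop even when $\FF_p[\Sigma_n]$ is semisimple.

\begin{cor}
There is a diagram whose configuration variety is not normal.
\end{cor}
\begin{proof}
Apply Theorem~\ref{universal} to $V=\langle1,t^2,t^3\rangle$. If $\mathcal F_D$ were normal, the ring $\bigoplus_k\Sch^{kD}$ would agree with its normalization in large degrees. The function $t=\alpha t^3/\alpha t^2$ is a ratio of two elements of $H^D_\lambda$, and $(\alpha^kt)^2\in\Sch^{2kD}$. So for large $k$, the function $\alpha^kt$ would lie in $\Sch^{kD}$, and hence in $H^{kD}_{k\lambda}$. This is impossible, since $t\notin V^k$.
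\end{proof}

\section{Rings of invariants}

In this section, we disprove the Popov--Pommerening conjecture. We work over an algebraically closed field $K$.

For unipotent subgroups, the conjecture reads as follows (see \cite{Berczi}). Let $G$ be reductive, and let $U\subset G$ be a closed unipotent subgroup normalized by a maximal torus. Then $K[X]^U$ is finitely generated for every affine $G$-variety $X$.

\begin{defn}
The \emph{group of the diagram} $D\subset[r]\times[s]$ is
\[U_D=\left\{\begin{pmatrix}I_r&Z\\0&I_s\end{pmatrix}\ \middle|\ Z_{ij}=0\text{ for }(i,j)\notin D\right\}\subset GL_{r+s}.\]
\end{defn}

This is a product of commuting root subgroups, so it is unipotent and normalized by the diagonal torus. Let $GL_{r+s}$ act on the space $X$ of pairs $(A,B)$, where $A$ is a $2\times(r+s)$ matrix and $B$ is an $(r+s)\times b$ matrix, by $g(A,B)=(Ag^{-1},gB)$. Denote the columns of $A$ by $v_i,z_j\in K^2$ and the rows of $B$ by $q_i,u_j\in K^b$, where $i$ runs over the rows of the rectangle and $j$ over its columns. After a change of sign in $Z$, the group $U_D$ fixes all $v_i$ and $u_j$ and acts by
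\begin{equation}\label{action}
z_j\mapsto z_j+\sum_iZ_{ij}v_i,\qquad q_i\mapsto q_i-\sum_jZ_{ij}u_j.
\end{equation}
The linear map in $Z$ that appears here has the form of the transpose of the system in the proof of Lemma~\ref{reduce}. We will simplify it by a similar elimination until we reach the following classical action.

\begin{lemma}[Nagata \cite{Nagata}, Mukai \cite{Mukai}]\label{nagata}
Let $K'$ be a field, and let $u_1,\dots,u_m\in(K')^b$ have coordinates that are algebraically independent over the prime field. Let the vector group $N=\{a\in(K')^m\mid\sum_ja_ju_j=0\}$ act on $K'[t_1,\dots,t_m,w_1,\dots,w_m]$ by
\[t_j\mapsto t_j,\qquad w_j\mapsto w_j+a_jt_j.\]
The ring of invariants is not finitely generated if $(m,b)=(16,3)$, or if $K'$ has characteristic zero and $(m,b)=(8,4)$.
\end{lemma}

The first case is Nagata's example, without the torus factor of his group. (Removing it is harmless, as taking torus invariants preserves finite generation.) The second is a case of Mukai's theorem, which applies to a general $N\subset\CC^m$ of codimension $b$ whenever $\frac1b+\frac1{m-b}\le\frac12$. Finite generation is unaffected by field extension, so the choice of $K'$ does not matter.

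\begin{defn}
Let $D(m,b)$ be the diagram with rows $0,1,\dots,m$, columns $1,\dots,m,1',\dots,b'$, and boxes
\[(0,j),\qquad(j,j),\qquad(j,c')\qquad\text{for }j\in[m]\text{ and }c\in[b].\]
\end{defn}

Here $r+s=2m+b+1$, and there are $m(b+2)$ boxes.

\begin{thm}\label{PP}
The ring $K[X]^{U_D}$ is not finitely generated if $D=D(16,3)$, or if $K$ has characteristic zero and $D=D(8,4)$. Hence the Popov--Pommerening conjecture is false for $GL_{21}$ in characteristic zero and for $GL_{36}$ in every characteristic.
\end{thm}
\begin{proof}
Suppose that $K[X]^{U_D}$ is finitely generated. Let $K'$ be the field of rational functions over $K$ in the coordinates of all the vectors $u_j$ and $u_{c'}$, both coordinates of $v_0$, and the first coordinates $v_{j1}$ for $j\in[m]$. Let $S$ be the localization of $K[X]$ at the nonzero polynomials in these variables. Those polynomials are invariant, so $S^{U_D}$ is the corresponding localization of $K[X]^{U_D}$. It is therefore a finitely generated $K'$-algebra. Invariance is a polynomial identity in the $Z_{ij}$, so we may let the $Z_{ij}$ in \eqref{action} range over $K'$.

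The ring $S$ is a polynomial ring over $K'$, and we change its variables in three steps. For $j\in[m]$, replace $v_{j2}$ by $t_j=\det(v_0,v_j)$, and then replace $z_{j2}$ by $w_j=\det(z_j,v_j)$. This is allowed because $v_{01}$ and $v_{j1}$ are nonzero elements of $K'$. Next replace the $2b$ coordinates of $z_{1'},\dots,z_{b'}$ by the entries of the invariant matrix
\[AB=\sum_{i=0}^mv_iq_i+\sum_{j=1}^mz_ju_j+\sum_{c=1}^bz_{c'}u_{c'}.\]
This is allowed because $u_{1'},\dots,u_{b'}$ is a basis of $(K')^b$. The variables of $S$ are now
\[t_j,\quad w_j,\quad z_{j1},\quad q_j\quad(j\in[m]),\qquad q_0,\qquad AB.\]

We impose invariance for one kind of box at a time. The boxes $(j,1'),\dots,(j,b')$ translate $q_j$ by an arbitrary vector and fix every other variable. So an invariant does not involve $q_1,\dots,q_m$. Among the remaining variables, the box $(j,j)$ translates $z_{j1}$ by $Z_{jj}v_{j1}$ and fixes the rest, because $\det(v_j,v_j)=0$. So an invariant does not involve the $z_{j1}$ either. Thus $S^{U_D}$ is the subring of $K'[t,w,q_0,AB]$ that is invariant under the boxes $(0,j)$. Writing $a_j=Z_{0j}$, these act by
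\[w_j\mapsto w_j+a_jt_j,\qquad q_0\mapsto q_0-\sum_ja_ju_j.\]

The vectors $u_1,\dots,u_m$ span $(K')^b$. So a complement to $N$ in $(K')^m$ acts simply transitively on the values of $q_0$, and setting $q_0=0$ gives an isomorphism
\[S^{U_D}\cong K'[t,w]^N[AB].\]
Then the quotient $K'[t,w]^N$ is finitely generated, contradicting Lemma~\ref{nagata}.
\end{proof}

Adding an empty row to $D$ only adjoins invariant variables. So the conjecture also fails for every larger general linear group.

\section{Conclusion}

We have seen that the relationship between Specht modules and geometry, found for forests in \cite{Liu} and \cite{LiuThesis}, survives for all diagrams in a precise form. The diagram variety determines which irreducibles occur, bounds their multiplicities from below, and gives those multiplicities to leading order in the interior of the moment polytope. On the other hand, independence of the field, normality, and finite generation of invariants all fail for general diagrams. In particular, by Corollary~\ref{char}, no definition of standard tableaux for arbitrary diagrams can index a basis of the Specht module over every field.

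We have not characterized the diagrams for which Liu's conjecture holds exactly. By Theorem~\ref{main}(1) and Proposition~\ref{segre}, they are those for which $\dim\Sch^D$ equals a Segre number of $\mathcal G_D$. It would be interesting to express this condition in terms of the graph of $D$. One may also ask whether $\deg Y_{kD}/\dim S^{kD}$ always tends to 1. This does not follow from Theorem~\ref{main}, since the weights $\dim S^\mu$ vary exponentially over the moment polytope.

Finally, we do not know how small the counterexamples can be. What is the smallest diagram whose Specht module has a dimension that depends on the field? What is the smallest general linear group for which the Popov--Pommerening conjecture fails, and for which bipartite graphs $D$ does it hold for $U_D$?

\end{document}
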